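\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bd}{\mathrm{b}}
\newcommand{\Ist}{I^{\mathrm{st}}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
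\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tran}{Tran}

\begin{document}

\title[Endoscopy and reduction to depth zero]{Endoscopic transfer commutes with reduction to depth zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a $p$-adic field and $G$ a connected reductive group over $F$, with $p$ large. Every discrete series representation of $G(F)$ comes from a character twist of a depth-zero discrete series representation of a twisted Levi subgroup. We show that this passage, once rectified by a set of $\chi$-data, commutes with endoscopic transfer. It follows that the refined local Langlands conjecture for discrete series, including stability and the endoscopic character identities, holds in every depth as soon as it holds in depth zero. We also obtain these identities unconditionally for all discrete parameters whose $\mathrm{SL}_2$ is principal in the centralizer of wild inertia.
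\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over a $p$-adic field $F$, with $p$ large. The discrete series of $G(F)$ can be built from the depth-zero discrete series of twisted Levi subgroups. In this paper, we prove that a suitably rectified form of this construction commutes with endoscopic transfer. The result covers all discrete series, supercuspidal or not, on all inner forms.

On the dual side, a discrete parameter factors through the L-group of the twisted Levi subgroup dual to the centralizer of wild inertia. The L-embedding involved depends on a set of $\chi$-data. We use the same $\chi$-data to split a metaplectic cover over the twisted Levi subgroup. The character of the resulting Weil representation is exactly the discrepancy between the transfer factors of the two groups.

\subsection{Background}

For the inner forms of $\mathrm{GL}_n$, Bushnell and Henniart \cite{BH} describe the Jacquet--Langlands correspondence on essentially tame supercuspidal representations by means of a rectifying character of an elliptic torus. Tam \cite{Tam} factorizes this character over the Galois orbits of roots. He deduces that the Langlands parameters of these representations are obtained from characters of tori through the admissible embeddings of Langlands and Shelstad \cite{LS87}.

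For a general tame group, Kaletha \cite{Kal19} turns a description of this kind into a construction of regular supercuspidal L-packets. Fintzen, Kaletha and Spice \cite{FKS} prove, for $p$ large, that these packets satisfy the endoscopic character identities. For the other supercuspidal parameters they prove stability and some of the identities.

All of these representations are attached to characters of tori, and their parameters are trivial on the Deligne $\mathrm{SL}_2$. The remaining discrete parameters should account for the non-supercuspidal discrete series and for the singular supercuspidal representations. In positive depth, their character identities have been obtained for particular groups, such as the classical groups \cite{Art13} and $\mathrm{G}_2$ \cite{Tak}, by methods special to those groups.

A general strategy is to reduce to depth zero. For Hecke algebras this is done by Adler, Fintzen, Mishra and Ohara \cite{AFMO}, and for categories of representations by Dat and Fintzen \cite{DF}, who discuss its expected use for the Langlands correspondence. Mishra \cite{Mis} compares the reductions of representations and of parameters. However, L-packets and their internal structure are pinned down by identities between the characters of \emph{different} groups, and an equivalence of categories does not by itself transport such identities. This is the problem we solve.

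\subsection{Main results}

We call a semisimple element $\beta$ of the Lie algebra $\fg$ \emph{generic} if every root takes at $\beta$ either the value $0$ or a value of absolute value greater than $1$. Its centralizer $M$ is a twisted Levi subgroup, which we assume to be elliptic. The element $\beta$ represents a character $\theta$ of $M(F)$, and we say that a representation of $M(F)$ has \emph{type $\beta$} if it is the twist by $\theta$ of a representation of depth zero.

Choose tame $\chi$-data for the weights of the connected centre of $M$ on $\fg/\fm$. They define an L-embedding ${}^LM\rightarrow{}^LG$. In Theorem \ref{thm-corr} we attach to them a map $I_\beta$ from elliptic virtual characters of $M(F)$ of type $\beta$ to elliptic virtual characters of $G(F)$. This map takes discrete series to discrete series, and every discrete series representation of $G(F)$ is obtained in an essentially unique way.

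Now let $H$ be an elliptic endoscopic group of $G$, with a tame L-embedding ${}^LH\rightarrow{}^LG$. Let $\beta_H\in\fh$ have a quasi-split elliptic centralizer $M_H$, and suppose that it is generic for $G$. The elements of $\fg$ corresponding to $\beta_H$ form finitely many $G(F)$-conjugacy classes $\beta'$. Their centralizers $M'$ are inner forms of each other, and the L-embeddings make $M_H$ an endoscopic group of each of them. The following is a short form of the main result, Theorem \ref{thm-main}.

\begin{thm}\label{intro-main}
Let $\Sigma$ be a stable elliptic virtual character of $M_H(F)$ of type $\beta_H$.
\begin{enumerate}[(i)]
\item Summing the maps $I$ over the stable class of $\beta_H$ gives a stable virtual character $\Ist(\Sigma)$ of $H(F)$. Every stable combination of discrete series characters of $H(F)$ is a sum of such characters.
\item With Whittaker-normalized transfer factors on both sides, we have
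$$\Tran_H^G\big(\Ist(\Sigma)\big)=\sum_{\beta'}I_{\beta'}\big(\Tran_{M_H}^{M'}\Sigma\big).$$
\end{enumerate}
\end{thm}

This theorem assumes no case of the local Langlands correspondence. It has two consequences for that correspondence, made precise in Theorem \ref{thm-LLC} and Corollary \ref{cor-St}.

\begin{cor}\label{intro-LLC}
Suppose that the refined local Langlands conjecture, with stability and endoscopic character identities, holds for the depth-zero discrete series of the $F$-groups of rank at most $n$. Then it holds for all discrete series of these groups, and the parameter of $I_\beta(\pi)$ is the composition of that of $\pi$ with ${}^LM\rightarrow{}^LG$.
\end{cor}

\begin{cor}\label{intro-St}
Let $\varphi$ be a discrete parameter whose restriction to $\mathrm{SL}_2$ is principal in the centralizer of the image of wild inertia. Then, with no hypothesis in depth zero, there is an explicit packet of discrete series attached to $\varphi$ which has the predicted internal structure, is stable, and satisfies the endoscopic character identities.
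\end{cor}

When the centralizer is a torus, Corollary \ref{intro-St} is the case already known from \cite{FKS}. In all other cases $\varphi$ is non-trivial on $\mathrm{SL}_2$. The group may be of any type, for instance a spin group or $\mathrm{E}_8$.

We explain the proof. Write an elliptic element as $s\exp Y$, with $s$ topologically semisimple, and take the Fourier transform of a character in the variable $Y$. This gives a function of pairs $(s,X)$. On such functions, $I_\beta$ is multiplication by an explicit factor $\nu(s)$ followed by extension by zero. Endoscopic transfer commutes with the Fourier transform, by a theorem of Waldspurger. Theorem \ref{intro-main} thus becomes a pointwise identity between $\nu$ and the transfer factors. At no stage do we need to know the values of a depth-zero character.

\subsection{Relation with previous results}

That discrete series can be parametrized by depth-zero data is not new; see \cite{Yu01,Kim} for supercuspidal representations and \cite{AFMO,DF} in general. We construct $I_\beta$ directly because Theorem \ref{intro-main} depends on its exact normalization. We neither use nor prove a comparison with the functors in those papers.

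The compact subgroups in Section \ref{sec-symp} are those of Yu \cite{Yu01}. In place of the sign character of \cite{FKS} we use the Weil representation over $F$, in the integral form due to Howe (see \cite{Tho}), with the splitting over unitary groups found by Kudla \cite{Kud}. Metaplectic covers of stabilizers go back to Duflo's orbit method \cite{Duf}. Fintzen and Kaletha \cite{FK} have recently recast Yu's construction in terms of the double covers of \cite{KalDC}, and Section \ref{sec-symp} is close in spirit to their work.

The study of characters through Fourier transforms supported near $\beta$ comes from Kim and Murnaghan \cite{KM} and Spice \cite{Spi}. Our exhaustion argument follows Kim's use of the Plancherel formula \cite{Kim}, with the depth-zero projector of \cite{BKV}. Waldspurger's theorem is used for supercuspidal packets in \cite{DR,Kal15,FKS}. The L-embeddings of twisted Levi subgroups are Kaletha's \cite{KalDC}.

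\begin{rmk}
We assume throughout that $p>c(n)\,e(F/\mathbb{Q}_p)$, where $c(n)$ depends only on a bound $n$ for the rank. A condition of the same kind is used for the character identities in \cite{FKS}, whereas \cite{BH,Tam} allow every $p$. The depth-zero hypothesis of Corollary \ref{intro-LLC} is not proved here, and we do not discuss the internal structure of non-discrete tempered packets.
\end{rmk}

\subsection{Notations}

We write $\fo$ for the ring of integers of $F$, and $\varpi$ for a prime element. The Galois, Weil and wild inertia groups are $\Gamma_F$, $\cW_F$ and $P_F$. We fix a character $\psi$ of $F$ which is trivial on $\varpi\fo$ but not on $\fo$. Duals of lattices and self-dual measures are taken with respect to $\psi$.

If $q$ is a non-degenerate quadratic form over $F$, its Weil index is $\gamma(q)=\int\psi(q(v))\,dv$. Here the measure is self-dual for the bilinear form of $q$, and the integral is over any lattice containing its dual.

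Gothic letters denote the $F$-points of Lie algebras, and $gX$ means $\mathrm{Ad}(g)X$. We write $A_G$ for the maximal split central torus of $G$, $R(G,T)$ for the roots of a maximal torus $T$, and $G_s$ for the connected centralizer of $s$. A superscript $s$ denotes the fixed points of $s$. For a point $x$ of the reduced building, $G_x$ is its stabilizer in $G(F)$, and $G_{x,t}$ and $\fg_{x,t}$ are the Moy--Prasad filtrations. Discrete series have unitary central characters, and parameters are bounded on $\cW_F$. We write $\Theta_\pi$ for the character of $\pi$ and $d(\pi)$ for its formal degree.

\section{Some basic setups}

\subsection{Conditions on $p$}

We consider connected reductive $F$-groups of absolute rank at most $n$, and put $e=e(F/\mathbb{Q}_p)$. Up to isomorphism, there are finitely many root data of rank at most $n$ equipped with a finite group of automorphisms. Hence there is a constant $c(n)$ such that the following properties hold for all these groups when $p>c(n)e$.

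\begin{enumerate}[(P1)]
\item The prime $p$ is odd and divides the order of no finite subgroup of $\mathrm{GL}_n(\mathbb{Z})$. So all tori are tame, and $p$ is prime to the orders of Weyl groups and to the determinants of Cartan matrices.

\item The exponential $Y\mapsto e^Y$ is a homeomorphism from the topologically nilpotent elements of $\fg$ onto the topologically unipotent elements of $G(F)$, with Jacobian of absolute value $1$. We have $e^Y\in G_x$ if and only if $Y\in\fg_{x,0}$, and then $\exp(Y+\fg_{x,0+})=e^YG_{x,0+}$. See \cite[Appendix B]{DR}.

\item There is an invariant symmetric bilinear form $B$ on $\fg$ for which the dual of $\fg_{x,t}$ is $\fg_{x,(-t)+}$. We take $B$ to come from a positive definite integral form on $X_*(T)$, invariant under the Weyl and Galois groups, whose discriminant and values on coroots are prime to $p$. It then induces such forms on inner forms, endoscopic groups and reductive subgroups of maximal rank.

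\item We have $p>e\dim\fg+2$. Let $\fa$ be an $\fo$-Lie lattice of topologically nilpotent elements. By Engel's theorem, a product of $e\dim\fg$ operators from $\ad\fa$ is divisible by $p$ on any $\fa$-stable lattice. This absorbs the denominators of the exponential and Campbell--Hausdorff series. Thus $\exp\fa$ is a group, and for $Y,Y'\in\fa$,
$$\log(e^Ye^{Y'})\equiv Y+Y'+\tfrac12[Y,Y']\mod[\fa,[\fa,\fa]].$$
Also, if $(\ad Y)^iX$ lies in an $\fa$-stable lattice for some $i\leq2$, then so does $(\ad Y)^kX/k!$ for all $k\geq i$.

\item DeBacker's homogeneity theorem \cite[Theorem 2.1.5]{DeB} holds. We use this case of it: if an invariant distribution supported on the topologically nilpotent elements vanishes on $C(\fg_{x,0}/\fg_{x,0+})$ for all $x$, then it vanishes on $C_c(\fg/\fg_{x,0+})$ for all $x$.
\end{enumerate}

For a subspace $V\subseteq\fg$ on which $B$ is non-degenerate, $\gamma(V)$ denotes the Weil index of $\frac12B(v,v)$. Unless stated otherwise, $V$ carries the self-dual measure for $B$. The group $G(F)$ carries the measure corresponding to that of $\fg$. When a maximal torus $T$ appears as a centralizer, $T(F)$ and $\ft$ carry corresponding Haar measures, normalized below if $T$ is elliptic.

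\subsection{Pairs and Fourier transforms}

Put $\Lambda=\{\lambda(\varpi)\mid\lambda\in X_*(A_G)\}$. We call $s\in G(F)$ \emph{topologically semisimple} if $s^k\in\Lambda$ for some $k$ prime to $p$.

\begin{defn}
A \emph{pair} of $G$ is $y=(s,X)$, where $s$ is topologically semisimple and $X\in\fg_s$. It is \emph{regular} if its centralizer in $G$ is a maximal torus $T_y$, and then \emph{elliptic} if $T_y$ is elliptic.
\end{defn}

For a regular pair we put $D(y)=|\det(\ad X\mid\fg_s/\ft_y)|$. By the topological Jordan decomposition, $(s,X)\mapsto se^X$ identifies the pairs in which $X$ is topologically nilpotent with the elements of $G(F)$ that are compact modulo $\Lambda$. Regular pairs then correspond to strongly regular elements, and $D$ to the Weyl discriminant. We regard any function on $G(F)$ as a function on pairs, equal to zero when $X$ is not topologically nilpotent.

All functions and representations will transform under $\Lambda$ by a unitary character $\zeta$. We fix $\zeta$ in each argument, and take direct sums over $\zeta$ in the statements. A \emph{test function} is a locally constant function on $G(F)$ with compact support modulo $\Lambda$. For such a function, put
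$$\hat f(s,X)=\int_{\fg_s}f(s,Y)\psi(-B(X,Y))\,dY,\qquad O(y,f)=D(y)^{1/2}\int_{G(F)/T_y(F)}f(gy)\,dg,$$
and define $O(y,\hat f)$ in the same way. For elliptic $T$ we take $\vol(T(F)/\Lambda)=1$.

Let $\cI(G)$ be the space of $G(F)$-invariant functions $\Phi$ on regular pairs such that each $\Phi(s,\cdot)$ is the normalized orbital integral $O^{G_s}(\cdot,h_s)$ of some $h_s\in C_c^\infty(\fg_s)$. We define
$$\Phi^\sharp(s,X)=\gamma(\fg_s)^{-1}O^{G_s}(X,\hat h_s).$$
By the density of regular orbital integrals \cite{HC}, this is a well-defined bijection of $\cI(G)$. If $f$ is a test function, then $O(\cdot,f)\in\cI(G)$. Indeed, the conjugacy class of $s$ is closed, so we can take for $h_s$ a finite linear combination of the functions $X\mapsto f(g(s,X))$. The same combination gives
\begin{equation}\label{eq-sharp}
O(\cdot,f)^\sharp(s,X)=\gamma(\fg_s)^{-1}O((s,X),\hat f).
\end{equation}

We call $\Phi$ \emph{cuspidal} if it vanishes on non-elliptic pairs, and we call $f$ cuspidal if $O(\cdot,f)$ is. For cuspidal $\Phi$ and $\Phi'$, put
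$$\langle\Phi,\Phi'\rangle=\sum_T\frac1{\#W(G(F),T)}\sum_{s}\int_{\ft}\Phi(s,X)\overline{\Phi'(s,X)}\,dX.$$
Here $T$ ranges over the conjugacy classes of elliptic maximal tori, and $s$ over the topologically semisimple elements of $T(F)$ modulo $\Lambda$. This is a finite linear combination of the elliptic inner products on the Lie algebras $\fg_s$. The Fourier transform commutes with parabolic descent, and it preserves these inner products by the local trace formula \cite{Wal95}. Therefore
\begin{equation}\label{eq-unitary}
\Phi\text{ is cuspidal if and only if }\Phi^\sharp\text{ is, and }\langle\Phi^\sharp,\Phi'^\sharp\rangle=\langle\Phi,\Phi'\rangle.
\end{equation}

\subsection{Elliptic characters}

For an irreducible representation $\pi$, let $\Phi_\pi$ be the restriction of $D^{1/2}\Theta_\pi$ to the strongly regular elliptic elements, extended by zero. These functions span the space $\cE(G)$ of \emph{elliptic virtual characters}.

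We recall some facts from \cite{Kaz,Art93}. A test function is cuspidal if and only if it is annihilated by the characters of all properly induced representations. The space $\cE(G)$ consists of the functions $O(\cdot,f)$ with $f$ cuspidal, so it lies in $\cI(G)$. The $\Phi_\pi$ with $\pi$ in the discrete series are orthonormal. For cuspidal $f$, the Weyl integration formula and the Plancherel formula read
\begin{equation}\label{eq-planch}
\int_{G(F)/\Lambda}f\,\overline{\Theta}_\pi=\langle O(\cdot,f),\Phi_\pi\rangle,\qquad f(1)=\sum_{\pi\text{ discrete}}d(\pi)\langle O(\cdot,f),\Phi_\pi\rangle.
\end{equation}

\subsection{Generic elements}

A semisimple element $\beta$ is \emph{generic} if, for every root $\alpha$, either $d\alpha(\beta)=0$ or $|d\alpha(\beta)|>1$. Its centralizer $M$ is a twisted Levi subgroup, and $\beta$ is \emph{elliptic} if $A_M=A_G$.

An element of $\fm\otimes\bar F$ is \emph{bounded} if its semisimple part lies in $X_*(T)\otimes\fo_{\bar F}$ for some maximal torus $T$ of $M$. We write $\fm_\bd$ for the set of bounded elements, over $F$ or $\bar F$ according to the context. Over $F$ it is the open and closed set $\bigcup_x\fm_{x,0}$. A pair $(s,X)$ of $M$ lies \emph{over $\beta$} if $X\in\beta+\fm_\bd$.

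\begin{lem}\label{lem-generic}
\begin{enumerate}[(i)]
\item Every semisimple $X\in\fg$ lies in $\beta+\fm_\bd$ for some generic $\beta\in\fg$.
\item Let $\beta$ and $\beta'$ be generic over $\bar F$, and suppose that $\beta+\fm_\bd$ meets $\beta'+\fm'_\bd$. Then $M=M'$ and $\beta-\beta'$ is bounded. If moreover $\beta'$ is conjugate to $\beta$, then $\beta'=\beta$.
\end{enumerate}
In particular, if $g\in G(\bar F)$ and $g(\beta+\fm_\bd)$ meets $\beta+\fm_\bd$, then $g\in M$.
\end{lem}

\begin{proof}
For (i), choose $T$ with $X\in\ft$. The set $R_X=\{\alpha\mid|d\alpha(X)|\leq1\}$ is Galois stable. By (P1) it contains every root in its rational span, so it is the root system of a twisted Levi subgroup $M$. Let $\beta$ be the projection of $X$ to the centre of $\fm$. Again by (P1), $X-\beta$ is bounded. Hence $\beta$ is generic with centralizer $M$.

For (ii), let $X$ be the semisimple part of a common element. Its connected centralizer lies in both $M$ and $M'$. For a maximal torus of this centralizer, both groups have root system $R_X$. So $M=M'$ and $\beta-\beta'$ is bounded. Suppose that $\beta'=w\beta$ with $w$ in the Weyl group. The order of $w$ is prime to $p$, so the average $\beta''$ of the elements $w^i\beta$ differs from $\beta$ by a bounded element. As $w$ fixes $\beta''$, it is a product of reflections in roots vanishing at $\beta''$. These are roots of $M$, so $w\beta=\beta$.
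\end{proof}

Two generic elements are \emph{equivalent} if, after a conjugation by $G(F)$, they have the same centralizer and differ by a bounded element. \emph{Stable equivalence} is defined likewise, using $G(\bar F)$. By the lemma, every elliptic regular pair of $G$ is conjugate to a pair over an elliptic generic $\beta$, unique up to equivalence. A pair over $\beta$ has the same centralizer in $M$ and in $G$. Two such pairs are conjugate, or stably conjugate, in $G$ if and only if they are so in $M$.

\subsection{Representations of type $\beta$}

Let $\beta$ be central in $\fm$, and put $\psi_\beta(Y)=\psi(B(\beta,Y))$. There is a unitary character $\theta$ of $(M/M_{\mathrm{der}})(F)$ such that $\theta(e^Y)=\psi_\beta(Y)$ for all topologically nilpotent $Y$. An irreducible representation $\pi$ of $M(F)$ has \emph{type $\beta$} if $\theta^{-1}\otimes\pi$ has depth zero. Let $\cE(M)_\beta$ be the span of the corresponding $\Phi_\pi$.

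Let $\mathcal X$ represent the $M(F)$-orbits of barycentres of facets in the reduced building of $M$, and let $\dim x$ be the dimension of the facet of $x$. For $\pi$ of type $\beta$, let $\tau_x$ be the representation of $M_x$ on the vectors of $\pi$ transforming by $\theta$ under $M_{x,0+}$, twisted by the orientation character of the facet. The Euler--Poincar\'e function
\begin{equation}\label{eq-EP}
f_\pi=\sum_{x\in\mathcal X}\frac{(-1)^{\dim x}}{\vol(M_x/\Lambda)}\tr\tau_x
\end{equation}
is cuspidal and satisfies $O(\cdot,f_\pi)=\Phi_\pi$. See \cite[III.4]{SS}, and \cite{MS} for the resolution at level $0+$.

The next lemma is a form of the description of depth-zero characters in \cite{Wal21}.

\begin{lem}\label{lem-type}
An element $\Phi\in\cE(M)$ lies in $\cE(M)_\beta$ if and only if $\Phi^\sharp$ is supported on pairs over $\beta$. In this case it is orthogonal to $\Phi_\pi$ for every irreducible $\pi$ which is not of type $\beta$.
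\end{lem}

\begin{proof}
Twisting by $\theta$ translates the support of $\Phi^\sharp$ by $\beta$, so we may take $\beta=0$ and $\theta=1$. The function $Y\mapsto\tr\tau_x(s,Y)$ is invariant under $\fm^s_{x,0+}$, so its Fourier transform is supported in $\fm_{x,0}^s$. By (\ref{eq-sharp}) and (\ref{eq-EP}), the support condition is necessary.

Suppose that $\Phi$ satisfies the support condition. We may multiply each $\hat h_s$ by the characteristic function of the bounded set. Then $h_s$ is a finite sum of functions each invariant under some $\fm^s_{x,0+}$. Here $x$ is in the building of $M_s$, which is the fixed locus of $s$ \cite{PY}.

Let $\pi$ have positive depth, and let $Y\in\fm^s_{x,0}$ be topologically nilpotent. By the Schur--Zassenhaus theorem, every element of $se^YM_{x,0+}$ is conjugate under $M_{x,0+}$ to an element of $s\exp(Y+\fm^s_{x,0+})$. The conjugating element is unique modulo $M^s_{x,0+}$, and the conjugation map has Jacobian of absolute value $1$. So $\Theta_\pi$ has the same average on these two sets, and this average is zero because $\pi^{M_{x,0+}}=0$. By (P5), the distribution $\overline\Theta_\pi(s,\cdot)$ annihilates $h_s$. Summing over $s$ gives $\langle\Phi,\Phi_\pi\rangle=0$.

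Finally, write $\Phi=\Phi_0+\Phi_+$, with $\Phi_0$ a combination of characters of depth zero and $\Phi_+$ of positive depth. Then $\Phi_+$ also satisfies the support condition. It is therefore orthogonal to itself, and so it is zero.
\end{proof}

\section{Symplectic modules}\label{sec-symp}

In this section we fix an elliptic generic element $\beta$ with centralizer $M$. Let $V$ be the orthogonal complement of $\fm$ in $\fg$, and write $Y=Y_\fm+Y_V$ accordingly. Let $\delta$ be the automorphism $\ad\beta$ of $V$. The group $M$ preserves the symplectic form
$$\langle v,v'\rangle=B(\beta,[v,v'])=B(\delta v,v').$$

\subsection{Chi-data}

Let $V\otimes\bar F=\bigoplus_aV_a$ be the decomposition into weight spaces for $Z(M)^\circ$. Let $F_a$ and $F_{\pm a}$ be the fields of definition of $a$ and of $\{\pm a\}$. The weight $a$ is \emph{symmetric} if these fields differ.

We fix $\chi$-data for these weights. These are characters $\chi_a$ of $F_a^\times$ such that $\chi_{-a}=\chi_a^{-1}$ and $\chi_{\sigma a}=\chi_a\circ\sigma^{-1}$ for $\sigma\in\Gamma_F$, and such that $\chi_a$ extends the quadratic character attached to $F_a/F_{\pm a}$ when $a$ is symmetric. All our $\chi$-data are unitary and tamely ramified.

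Let $V'\subseteq V$ be a non-degenerate subspace stable under $Z(M)^\circ$. For an automorphism $C$ of $V'$ commuting with $Z(M)^\circ$, put
$$\chi(C\mid V')=\prod_{a\bmod\Gamma_F}\chi_a\big(\det(C\mid V'_a)\big).$$
If $C\in\mathfrak{sp}(V')$, let $\gamma(C\mid V')$ be the Weil index of $\frac12\langle Cv,v\rangle$.

\begin{lem}\label{lem-index}
If such a $C$ lies in $\mathfrak{sp}(V')$, then $\gamma(C\mid V')=\gamma(V')\chi(\delta C\mid V')$.
\end{lem}

\begin{proof}
We have $\langle Cv,v\rangle=B(\delta Cv,v)$, and $\delta C$ is self-adjoint for $B$. We may assume that the weights of $V'$ form one orbit under $\Gamma_F\times\{\pm1\}$.

If they are asymmetric, then both quadratic forms are hyperbolic. Also, $\delta C$ has the same determinant on $V'_a$ and $V'_{-a}$, so $\chi(\delta C\mid V')=1$.

If they are symmetric, then $V'\cong V'_a(F_a)$, and both quadratic forms are traces from $F_{\pm a}$ to $F$ of Hermitian forms on this space. The ratio of their discriminants is $\det(\delta C\mid V'_a)\in F_{\pm a}^\times$. Multiplying a Hermitian form of rank one by $c$ multiplies its Weil index by $\chi_a(c)$. The assertion follows by diagonalizing the two forms.
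\end{proof}

Let $g\in M(F)$ be semisimple, or such that $g-1$ is invertible on $V$. We define the \emph{rectifying factor}
$$\nu(g)=\gamma(V)^{-1}\chi\big(\delta^{-1}(g-1)\mid(g-1)V\big).$$
Let $T$ be a maximal torus of $M$. For a root $\alpha$ outside $M$, with restriction $a$ to $Z(M)^\circ$, put $\chi_\alpha=\chi_a\circ N_{F_\alpha/F_a}$. These characters are again $\chi$-data, which we call \emph{inflated}. For $g\in T(F)$ we have
\begin{equation}\label{eq-nu}
\nu(g)=\frac{\gamma(\fm)}{\gamma(\fg)}\prod_\alpha\chi_\alpha\left(\frac{\alpha(g)-1}{d\alpha(\beta)}\right),
\end{equation}
where the product is over the $\Gamma_F$-orbits of roots outside $M$ with $\alpha(g)\neq1$.

\subsection{The Weil representation}

In this subsection, $V$ carries the self-dual measure for $\langle\cdot,\cdot\rangle$. Let $(\rho,\cS)$ be the smooth irreducible Heisenberg representation, so that
$$\rho(v)\rho(v')=\psi(\tfrac12\langle v,v'\rangle)\rho(v+v').$$
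The elements $g\in M(F)$ for which $g-1$ is invertible on $V$ form a dense open set, because $Z(M)^\circ$ fixes no non-zero vector. For such $g$, put $C_g=(g-1)^{-1}+\frac12\in\mathfrak{sp}(V)$ and
$$\mathsf T(g)=|\det(g-1)|^{-1/2}\int_V\psi(\tfrac12\langle C_gv,v\rangle)\rho(v)\,dv.$$
On each vector of $\cS$, the integral over a large lattice is independent of the lattice.

\begin{prop}\label{prop-weil}
The map $g\mapsto\nu(g)\mathsf T(g)$ extends to a smooth representation $\omega$ of $M(F)$ on $\cS$, and $\omega(g)\rho(v)=\rho(gv)\omega(g)$.
\end{prop}

\begin{proof}
Substituting $v=(g-1)u$ shows that $\mathsf T(g)$ is a multiple of $\int\rho(gu)\rho(-u)\,du$. So it intertwines $\rho$ with $\rho\circ g$. When $g-1$, $h-1$ and $gh-1$ are invertible, we have
$$C_g+C_h=(g-1)^{-1}(gh-1)(h-1)^{-1},\qquad\mathsf T(g)\mathsf T(h)=\gamma(C_g+C_h\mid V)\,\mathsf T(gh).$$
The second formula is classical; see \cite{Tho}. Its two sides are proportional by Schur's lemma. The constant is read off from the coefficient of $\rho(0)$, which on the left is $|\det(g-1)\det(h-1)|^{-1/2}$ times
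$$\int_V\psi(\tfrac12\langle(C_g+C_h)v,v\rangle)\,dv=\gamma(C_g+C_h\mid V)\,|\det(C_g+C_h)|^{-1/2}.$$

By Lemma \ref{lem-index} and the multiplicativity of $\chi$, we obtain $\nu(g)\nu(h)\gamma(C_g+C_h\mid V)=\nu(gh)$. Thus $\nu\mathsf T$ is multiplicative on a dense open set, and it extends uniquely to a homomorphism \cite[no.~42]{Wei}. For $\xi\in\cS$, the map $g\mapsto\omega(g)\xi$ is locally constant on that open set, hence everywhere.
\end{proof}

\begin{rmk}
Two sets of $\chi$-data differ by a set of $\zeta$-data. By the proposition, the corresponding representations $\omega$ differ by a character of $M(F)$. This is the counterpart, for a twisted Levi subgroup, of the product of $\zeta$-data in \cite{Tam}.
\end{rmk}

\begin{lem}\label{lem-trace}
Let $s\in M(F)$ be topologically semisimple, and write $V=V^s\oplus V'$ with $V'=(s-1)V$. Let $L^0\subset V^s$ be a self-dual lattice, and let $L'\subset V'$ be an $s$-stable lattice contained in its dual. If $u\in M_s(F)$ is topologically unipotent and preserves $L^0$ and $L'$, then
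$$\tr\big(\omega(su)\mid\cS^{L^0\oplus L'}\big)=\gamma(V^s)\nu(s).$$
\end{lem}

\begin{proof}
The trace is locally constant in $u$, and $M_s$ contains $Z(M)^\circ$. So we may assume that $g-1$ is invertible, where $g=su$. The compression of $\rho(v)$ to $\cS^{L^0\oplus L'}$ has trace $\vol(L')^{-1}$ if $v\in L^0\oplus L'$, and trace $0$ otherwise. The required trace is therefore
$$\nu(g)\,|\det(g-1)|^{-1/2}\vol(L')^{-1}\int_{L^0\oplus L'}\psi(\tfrac12\langle C_gv,v\rangle)\,dv.$$

On $V'$, the operator $g-1$ is an automorphism of $L'$, so the integrand is $1$ on $L'$. On $V^s$, the operator $C_g^{-1}=2(u-1)(u+1)^{-1}$ preserves $L^0$. Hence $L^0$ contains its dual for $\langle C_g\cdot,\cdot\rangle$, and the integral over $L^0$ is $\gamma(C_g\mid V^s)|\det(g-1)|^{1/2}$. By Lemma \ref{lem-index}, the trace equals
$$\nu(g)\gamma(C_g\mid V^s)=\gamma(V^s)\gamma(V)^{-1}\chi\big(\delta^{-1}(g-1)\mid V'\big)\,\chi\big(\tfrac12(u+1)\mid V^s\big).$$
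Since the $\chi$-data are tame, the last factor is $1$, and we may replace $g$ by $s$ in the preceding one.
\end{proof}

\subsection{Some subgroups}

Let $x$ be a point in the reduced building of $M$, which we regard as a subset of that of $G$. For $r>0$, let $V(r)\subseteq V$ be the subspace on which the eigenvalues of $\delta$ have valuation $-r$. Put $V(0)=\fm$. These subspaces are orthogonal, and $\fg_{x,t}$ is the direct sum of its intersections $V(r)_{x,t}$ with them. For $r>0$ we have $\delta V(r)_{x,t}=V(r)_{x,t-r}$. The bracket $[V(r),V(r')]$ lies in $V(r)$ if $r>r'$, and in $\bigoplus_{r''\leq r}V(r'')$ if $r=r'$.

We define the lattices
$$L=\bigoplus_{r>0}V(r)_{x,r/2},\qquad L_+=\bigoplus_{r>0}V(r)_{x,(r/2)+},$$
$$\fj=\fm_{x,0+}\oplus L,\qquad\fj_+=\fm_{x,0+}\oplus L_+.$$
The dual of $L$ is $L_+$ for $\langle\cdot,\cdot\rangle$, and it is $\delta L_+$ for $B$. We have $[\fj,\fj]\subseteq\fj_+$ and $[\fj,\fm_{x,0}\oplus L]\subseteq\fj$. Taking duals for $B$ gives
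\begin{equation}\label{eq-dual}
[\fj,\fm_{x,0}\oplus\delta L]\subseteq\fm_{x,0}\oplus\delta L_+,\qquad[\fj,\fm_{x,0}\oplus\delta L_+]\subseteq\fm_{x,0+}\oplus\delta L_+.
\end{equation}
Put $J=\exp\fj$ and $K_x=M_xJ$. Then $J\cap M(F)=M_{x,0+}$ and $K_x\cap M(F)=M_x$.

Let $\tau$ be a finite-dimensional representation of $M_x$ on which $M_{x,0+}$ acts by $\theta$. We define a representation $\lambda(\tau)$ of $K_x$ on $\tau\otimes\cS^{L_+}$ by
$$m\mapsto\tau(m)\otimes\omega(m)\quad(m\in M_x),\qquad e^Y\mapsto\psi_\beta(Y)\otimes\rho(Y_V)\quad(Y\in\fj).$$
The second formula defines a representation of $J$ by (P4), because $\psi_\beta([Y,Y'])=\psi(\langle Y_V,Y'_V\rangle)$. The group $M_{x,0+}$ acts trivially on $L/L_+$, so it acts on $\cS^{L_+}$ by scalars. These scalars are $1$, by Lemma \ref{lem-trace} with $s=1$. Hence the two formulas agree on $M_{x,0+}$, and $\lambda(\tau)$ is well defined.

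Let $f_M=\tr\tau$ and $f_G=\tr\lambda(\tau)$, extended by zero. We now return to the measures defined by $B$. Since $\vol(L^s)\vol(\delta L^s_+)=1$, we have
\begin{equation}\label{eq-vol}
[L^s:L^s_+]^{-1/2}\vol(L^s)=|\det(\delta\mid V^s)|^{-1/2}
\end{equation}
for every topologically semisimple $s\in M_x$. We also have $\dim\cS^{L_+}=[L:L_+]^{1/2}$ and $\vol(K_x/\Lambda)=\vol(M_x/\Lambda)\vol(L)$. The case $s=1$ therefore gives
\begin{equation}\label{eq-degree}
\frac{f_G(1)}{\vol(K_x/\Lambda)}=|\det\delta|^{1/2}\frac{f_M(1)}{\vol(M_x/\Lambda)}.
\end{equation}

\subsection{Fourier transforms of types}

\begin{prop}\label{prop-fourier}
The function $\hat f_G$ is supported on the $K_x$-conjugates of the pairs $(s,X)$ with $s\in M_x$ and $X\in\beta+\fm^s_{x,0}$. At these pairs,
$$\gamma(\fg_s)^{-1}|\det(\delta\mid V^s)|^{1/2}\hat f_G(s,X)=\nu(s)\,\gamma(\fm_s)^{-1}\hat f_M(s,X).$$
\end{prop}

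\begin{proof}
The function $f_G(s,\cdot)$ vanishes unless $s\in K_x$. By the Schur--Zassenhaus theorem, such an $s$ is $J$-conjugate into $M_x$. So we fix $s\in M_x$, and define a function on $\fg_s$ by
$$h(Y)=f_M(s,Y_\fm)\mathbf 1_{L^s}(Y_V).$$
It satisfies $h(Y+Z)=\psi_\beta(Z)h(Y)$ for $Z\in\fj^s$. We first show that
\begin{equation}\label{eq-kirillov}
f_G(s,Y)=\gamma(V^s)\nu(s)[L^s:L^s_+]^{1/2}\int_{J^s}h(kY)\,dk,
\end{equation}
where $dk$ has total mass $1$.

A topologically unipotent element of $K_x$ lies in $\exp(\fo Y_0+\fj)$ for some topologically nilpotent $Y_0\in\fm_{x,0}$. Hence both sides of (\ref{eq-kirillov}) vanish outside the union of the Lie lattices
$$\fa=\fu\oplus L^s,\qquad\fu=\fo Y_0+\fm^s_{x,0+},$$
where $Y_0\in\fm^s_{x,0}$ is topologically nilpotent. Fix such a $Y_0$. It acts nilpotently on the symplectic space $L^s/L^s_+$, so it preserves a self-dual lattice $L^0$ with $L^s_+\subseteq L^0\subseteq L^s$. Then $\fq=\fu\oplus L^0$ is a Lie lattice, and $\psi_\beta$ is trivial on $[\fq,\fq]$.

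Put $\cS_0=\cS^{L^0+L_+}$. The space $\cS^{L_+}$ is the direct sum of the spaces $\rho(v)\cS_0$, for $v\in L^s/L^0$. So the restriction of $\lambda(\tau)$ to $\langle s\rangle\times\exp\fa$ is induced from the representation of $\langle s\rangle\times\exp\fq$ on $\tau\otimes\cS_0$. For $Y\in\fq$, the element $e^{-Y_\fm}e^Y$ acts trivially on this space. By Lemma \ref{lem-trace}, the trace of $se^Y$ on it is $\gamma(V^s)\nu(s)h(Y)$. The formula for an induced character now gives (\ref{eq-kirillov}) on $\fa$, but with $h\mathbf 1_\fq$ in place of $h$.

For $Y\in\fa$ and $v\in L^0$ we have $[v,Y]\in\fq\cap\fj$. Hence, by (P4),
$$h(e^vY)=\psi(\langle v,Y_V\rangle)h(Y).$$
The average of this over $v\in L^0$ is $(h\mathbf 1_\fq)(Y)$. So $h$ and $h\mathbf 1_\fq$ have the same $J^s$-average on $\fa$, which proves (\ref{eq-kirillov}).

We now take Fourier transforms. We have
$$\hat h(X)=\vol(L^s)\hat f_M(s,X_\fm)\mathbf 1_{\delta L^s_+}(X_V),$$
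and $\hat f_M(s,\cdot)$ is supported on $\beta+\fm^s_{x,0}$ and invariant under $\fm^s_{x,0+}$.

Put $L(t)=\bigoplus_{r>0}V(r)_{x,t+r/2}$, and let $2\epsilon$ be the least $r>0$ that occurs. Suppose that $X\in\beta+\fm^s_{x,0}+\delta v$, with $v\in L(t)^s$ and $t>0$. The bracket relations give
$$[v,\fm_{x,0}\oplus\delta L(t)]\subseteq\fm_{x,0}\oplus\delta L(t+\epsilon),$$
and so $e^vX\in\beta+\fm^s_{x,0}+\delta L(t+\epsilon)^s$. By iteration, every element in the support of $\hat h$ is $J^s$-conjugate into $\beta+\fm^s_{x,0}$. This proves the assertion on the support.

Finally, let $X\in\beta+\fm^s_{x,0}$ and $Z\in\fj^s$. By (\ref{eq-dual}), the $V$-component of $e^ZX$ is congruent to $-\delta Z_V$ modulo $\delta L_+$. So $\hat h(e^ZX)=0$ unless $Z\in\fj^s_+$. In that case, (\ref{eq-dual}) also gives $\hat h(e^ZX)=\hat h(X)$. Therefore
$$\int_{J^s}\hat h(kX)\,dk=[L^s:L^s_+]^{-1}\vol(L^s)\hat f_M(s,X).$$
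We conclude by (\ref{eq-kirillov}), (\ref{eq-vol}) and $\gamma(\fg_s)=\gamma(\fm_s)\gamma(V^s)$.
\end{proof}

\begin{cor}\label{cor-orbital}
The function $O(\cdot,f_G)^\sharp$ is supported on the conjugates of pairs over $\beta$. For a regular pair $y=(s,X)$ over $\beta$, we have
$$\frac{O(\cdot,f_G)^\sharp(y)}{\vol(K_x/\Lambda)}=\nu(s)\frac{O(\cdot,f_M)^\sharp(y)}{\vol(M_x/\Lambda)}.$$
\end{cor}

\begin{proof}
By Lemma \ref{lem-generic}, $\hat f_G(gy)\neq0$ implies that $g\in K_xM(F)$. Since $K_x\cap M(F)=M_x$, the same lemma shows that the formula of Proposition \ref{prop-fourier} holds at all pairs over $\beta$: both sides vanish at those not listed there. As $\hat f_G$ is $K_x$-invariant,
$$\int_{G(F)/T_y(F)}\hat f_G(gy)\,dg=\frac{\vol(K_x/\Lambda)}{\vol(M_x/\Lambda)}\int_{M(F)/T_y(F)}\hat f_G(my)\,dm.$$
It remains to apply (\ref{eq-sharp}) and $D^G(y)=|\det(\delta\mid V^s)|D^M(y)$.
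\end{proof}

\section{The correspondence for discrete series}

\begin{thm}\label{thm-corr}
Let $\beta\in\fg$ be elliptic and generic, with centralizer $M$, and fix $\chi$-data as above.
\begin{enumerate}[(i)]
\item For every $\Phi\in\cE(M)_\beta$ there is a unique $I_\beta\Phi\in\cE(G)$ such that $(I_\beta\Phi)^\sharp$ is supported on the conjugates of pairs over $\beta$, and
\begin{equation}\label{eq-I}
(I_\beta\Phi)^\sharp(s,X)=\nu(s)\Phi^\sharp(s,X)
\end{equation}
at all regular pairs over $\beta$. The map $I_\beta$ preserves inner products.
\item If $\pi$ is a discrete series representation of type $\beta$, then $I_\beta\Phi_\pi=\Phi_{I_\beta(\pi)}$ for a discrete series representation $I_\beta(\pi)$ of $G(F)$. Its formal degree is $|\det\delta|^{1/2}d(\pi)$.
\item Let $\beta$ range over representatives of the equivalence classes of elliptic generic elements. Then $(\beta,\pi)\mapsto I_\beta(\pi)$ is a bijection onto the discrete series of $G(F)$.
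\end{enumerate}
\end{thm}

\begin{proof}
For $\pi$ irreducible of type $\beta$, and $\tau_x$ as in (\ref{eq-EP}), put
$$f^G_\pi=\sum_{x\in\mathcal X}\frac{(-1)^{\dim x}}{\vol(K_x/\Lambda)}\tr\lambda(\tau_x).$$
By Corollary \ref{cor-orbital}, $O(\cdot,f^G_\pi)^\sharp$ is the function prescribed in (i) for $\Phi=\Phi_\pi$. It is cuspidal, because $A_M=A_G$. By (\ref{eq-unitary}), and since $f_\pi^G$ is supported on elements that are compact modulo $\Lambda$, the function $f^G_\pi$ is cuspidal. So $I_\beta\Phi_\pi=O(\cdot,f^G_\pi)$ lies in $\cE(G)$. Uniqueness holds because $\sharp$ is injective.

The conjugacy classes of regular pairs over $\beta$ in $M$ inject into those of $G$, with the same centralizers. As $|\nu|=1$, it follows from (\ref{eq-unitary}) that $I_\beta$ preserves inner products. This proves (i). It also shows that inequivalent $\beta$ have orthogonal images.

Let $\pi$ be in the discrete series. Then $I_\beta\Phi_\pi$ has norm $1$. For a discrete series representation $\pi'$ of $G(F)$, the number
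$$\langle I_\beta\Phi_\pi,\Phi_{\pi'}\rangle=\sum_{x\in\mathcal X}(-1)^{\dim x}\dim\mathrm{Hom}_{K_x}(\lambda(\tau_x),\pi')$$
is an integer. By (\ref{eq-planch}) and (\ref{eq-degree}),
$$\sum_{\pi'}d(\pi')\langle I_\beta\Phi_\pi,\Phi_{\pi'}\rangle=f^G_\pi(1)=|\det\delta|^{1/2}d(\pi)>0.$$
So one of these integers is at least $1$. The Cauchy--Schwarz inequality forces $I_\beta\Phi_\pi=\Phi_{\pi'}$ for that $\pi'$. This proves (ii), and the injectivity in (iii).

For the surjectivity, put $\Xi_\beta=\sum d(\pi)\Phi_\pi$, a finite sum over the discrete series of $M(F)$ of type $\beta$ on which $\Lambda$ acts by $\zeta$. Let $e_x$ be the character of $\Lambda M_{x,0+}$ given by $\zeta$ and $\theta$, divided by $\vol(M_{x,0+})$ and extended by zero. Put
$$f_0=\sum_{x\in\mathcal X}\frac{(-1)^{\dim x}}{\vol(M_x/\Lambda)}e_x.$$
For irreducible $\pi$, the integral of $f_0\overline\Theta_\pi$ is $f_\pi(1)$ if $\pi$ has type $\beta$, and $0$ otherwise. By (\ref{eq-planch}) and Lemma \ref{lem-type}, it equals $\langle\Xi_\beta,\Phi_\pi\rangle$ in both cases. Hence $f_0$ is cuspidal and $O(\cdot,f_0)=\Xi_\beta$.

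The function $\hat e_x(s,\cdot)$ is zero for $s\notin\Lambda$, and for $s=1$ it is the characteristic function of $\beta+\fm_{x,0}$. Let $X\in\beta+\fm_\bd$ be regular and elliptic. Then $D^M(X)^{-1/2}O((1,X),\hat f_0)$ is the Euler characteristic of $\{x\mid X-\beta\in\fm_{x,0}\}$. This is a non-empty finite convex subcomplex of the building, so its Euler characteristic is $1$. By (\ref{eq-I}), the transform of $|\det\delta|^{1/2}I_\beta\Xi_\beta$ is supported on $s\in\Lambda$, and takes the value $\gamma(\fg)^{-1}D^G(X)^{1/2}$ at $(1,X)$.

Now let $\pi'$ be a discrete series representation of $G(F)$, and choose a cuspidal $f$ with $O(\cdot,f)=\Phi_{\pi'}$. Fourier inversion, the Weyl integration formula on $\fg$, Lemma \ref{lem-generic} and (\ref{eq-unitary}) give
$$d(\pi')=f(1)=\int_\fg\hat f(1,X)\,dX=\sum_\beta|\det\delta|^{1/2}\langle\Phi_{\pi'},I_\beta\Xi_\beta\rangle.$$
The left side is not zero, so $\pi'$ is one of the $I_\beta(\pi)$.
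\end{proof}

\begin{rmk}\label{rmk-indep}
The map $I_\beta$ does not change if we add to $\beta$ a bounded central element of $\fm$, because the $\chi$-data are tame. It depends on $B$ only through the linear form $B(\beta,\cdot)$. Indeed, Lemma \ref{lem-index} shows that this is true of $\gamma(V)\chi(\delta\mid V)$, hence of $\omega$ and of $\lambda(\tau)$.
\end{rmk}

\section{Endoscopic transfer}

\subsection{Transfer factors}\label{sec-factors}

Let $G^*$ be quasi-split, and let $Z$ be a finite central $F$-subgroup. We use the rigid inner twists $(G,\xi,z)$ of \cite{Kal16}, which are classified by $H^1(u\rightarrow W,Z\rightarrow G^*)$. Every inner form occurs for a suitable $Z$. For a subgroup of $\hat G$, a superscript $+$ denotes its preimage in the dual group of $G^*/Z$.

By an \emph{endoscopic triple} $(H,\kappa,\eta)$ we mean an elliptic refined endoscopic datum in the sense of \cite[5.3]{Kal16}, with semisimple element $\kappa$, realized by a bounded L-embedding $\eta:{}^LH\rightarrow{}^LG$. We require $\eta$ to be \emph{tame}, that is, trivial on $P_F$. We identify $A_H$ with $A_G$.

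If $G^*_{\mathrm{der}}$ is simply connected, then every elliptic datum has such a realization. An L-embedding exists by \cite{Lan}. It can be made tame by a central twist, because $\cW_F/P_F$ has $p$-cohomological dimension one, so that
\begin{equation}\label{eq-extend}
\parbox{0.8\textwidth}{every equivariant homomorphism from $P_F$ to a finite abelian $p$-group with a tame action of $\cW_F$ extends to a cocycle of $\cW_F$.}
\end{equation}
For other groups one first passes to a $z$-extension, as in \cite[4.4]{LS87}.

To normalize transfer factors, we fix a regular nilpotent element $N\in\fg^*$ and a Kostant section through it. Regular pairs $y_H$ of $H$ and $y=(s,X)$ of $G$ are \emph{related} if an admissible isomorphism $T_{y_H}\cong T_y=T$ carries $y_H$ to $y$. For a root $\alpha$, put
$$\alpha[y]=\begin{cases}\alpha(s)-1&\text{if }\alpha(s)\neq1,\\ d\alpha(X)&\text{if }\alpha(s)=1.\end{cases}$$
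Choose a regular $U\in\ft$, and let $U_0$ be its stable conjugate in the Kostant section. Choose $\chi$-data $\{\chi_\alpha\}$ for $R(G,T)$ and $\{\chi^H_\alpha\}$ for $R(H,T)$. Let $j^G_T$ and $j^H_T$ be the corresponding admissible embeddings of ${}^LT$ \cite[2.6]{LS87}. The relation $\eta\circ j^H_T=\mathbf a\cdot j^G_T$ defines a class $\mathbf a\in H^1(\cW_F,\hat T)$, hence a tame character of $T(F)$. We put
\begin{equation}\label{eq-Delta}
\Delta(y_H,y)=\frac{\gamma(\fh)}{\gamma(\fg)}\,\langle\inv(U_0,U),\kappa\rangle\,\langle\mathbf a,s\rangle\,
\frac{\prod_{\alpha\in R(G,T)/\Gamma_F}\chi_\alpha(\alpha[y]/d\alpha(U))}{\prod_{\alpha\in R(H,T)/\Gamma_F}\chi^H_\alpha(\alpha[y]/d\alpha(U))}.
\end{equation}

We explain why this is the usual transfer factor when $y$ is a group element $t=se^X$. In that case $\alpha[y]$ and $\alpha(t)-1$ differ by a $1$-unit. So the last two terms are $\Delta_{\mathrm{III}_2}$ and $\Delta_{\mathrm{II}}$, for the $a$-data $d\alpha(U)$. Two independent sets of $\chi$-data are allowed, because changing the $\chi$-data on one orbit has opposite effects on these two terms \cite[3.3, 3.5]{LS87}. By Kottwitz's theorem \cite[Theorem 5.1]{Kot99}, the term involving $\kappa$ accounts for $\Delta_{\mathrm I}$ and $\Delta_{\mathrm{III}_1}$. Finally, $\gamma(\fg^*)/\gamma(\fg)$ is the Kottwitz sign $e(G)$, and $\gamma(\fh)/\gamma(\fg^*)$ accounts for the $\epsilon$-factor in the Whittaker normalization \cite[\S4]{Kal15}.

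Thus $\Delta$ is $e(G)$ times the normalized factor of \cite[5.3]{Kal16}, with $\Delta_{\mathrm{IV}}$ omitted. The Whittaker datum is determined by $(N,B,\psi)$, and every Whittaker datum arises in this way. Formula (\ref{eq-Delta}) is unchanged when $X$ is multiplied by a square in $F^\times$. So it is independent of the auxiliary choices for all pairs.

\subsection{Transfer and Fourier transforms}

We call a cuspidal $\Sigma\in\cI(H)$ \emph{stable} if it is constant on stable conjugacy classes of regular pairs. We then put
$$(\Tran^G_H\Sigma)(y)=\sum_{y_H}\Delta(y_H,y)\Sigma(y_H),$$
where the sum is over the stable classes of pairs related to $y$.

By Arthur's theorems \cite[Theorems 6.1 and 6.2]{Art96}, the transfer of a stable element of $\cE(H)$ lies in $\cE(G)$. By the same theorems, for combinations of discrete series characters, stability and transfer identities hold as identities of distributions once they hold on the elliptic set. So it suffices to work with the spaces $\cE$.

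\begin{prop}\label{prop-transfer}
A cuspidal $\Sigma\in\cI(H)$ is stable if and only if $\Sigma^\sharp$ is stable. In this case $(\Tran^G_H\Sigma)^\sharp=\Tran^G_H(\Sigma^\sharp)$.
\end{prop}

\begin{proof}
We reduce to Lie algebras. Let $H_1$ be an elliptic endoscopic group of a group $G_1$. Waldspurger's theorem \cite{Wal97}, which is unconditional by \cite{Wal06,Ngo}, says that if $h$ and $h'$ have matching orbital integrals on $\fg_1$ and $\fh_1$, then so do $\gamma(\fg_1)^{-1}\hat h$ and $\gamma(\fh_1)^{-1}\hat h'$. The exponent is $-1$ because our Fourier kernel is $\psi(-B)$. For the bilinear elliptic pairing, the Fourier transform is its own transpose, and $\Tran$ is the transpose of the transfer of functions. So the Lie algebra analogue of the proposition holds; see also \cite[\S3]{Art96}.

Every topologically semisimple $s\in H(F)$ is stably conjugate to some $s^*$ with $H_{s^*}$ quasi-split \cite[\S3]{Kot82}. The function $\Sigma$ is stable if and only if, for all such stable conjugations, $\Sigma(s^*,\cdot)$ is stable and $\Sigma(s,\cdot)$ is its transfer with factor $1$. This gives the first assertion.

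For the second, fix $s\in G(F)$ with $A_{G_s}=A_G$. Choose representatives $s_H$, with $H_{s_H}$ quasi-split, of the stable classes in $H(F)$ which correspond to $s$. A stable class of pairs related to $(s,X)$ has members $(s_H,X_H)$ for exactly one $s_H$. These $X_H$ make up a number of stable classes in $\fh_{s_H}$ which depends only on $s_H$. It is the number of $F$-points of the component group of the centralizer of $s_H$.

The admissible isomorphisms carrying $s_H$ to $s$ fall into finitely many classes under $H_{s_H}(\bar F)\times G_s(\bar F)$. By the descent theorem \cite[1.4 and Theorem 1.6.A]{LS90}, each class that contributes makes $H_{s_H}$ an elliptic endoscopic group of $G_s$. Moreover, on this class $\Delta$ is a constant multiple of the Lie algebra transfer factor near $0$, and hence everywhere by homogeneity. We obtain a finite sum
$$(\Tran^G_H\Sigma)(s,\cdot)=\sum_ic_i\Tran_{\fh_{s_i}}^{\fg_s}\big(\Sigma(s_i,\cdot)\big),$$
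whose data do not depend on the stable function $\Sigma$. We apply the Lie algebra statement to each term.
\end{proof}

\subsection{Admissible embeddings of twisted Levi subgroups}\label{sec-embed}

We call a generic $\beta\in\fg^*$ \emph{based} if it is the semisimple part of an element $\beta+N_M$ of the Kostant section. Every generic element of an inner twist of $G^*$ is stably conjugate to a unique based one. Let $M^*$ be the centralizer of a based elliptic $\beta$. The element $N_M$ is regular nilpotent in $\fm^*$. So $M^*$ is quasi-split, and we use $N_M$ to normalize its transfer factors.

Let $(G,\xi,z)$ be a rigid inner twist, and let $\beta'=\xi(g\beta)\in\fg$ have centralizer $M'$. Then $\xi\circ\mathrm{Ad}(g)$ and the cocycle $\sigma\mapsto g^{-1}z(\sigma)\sigma(g)$ make $M'$ a rigid inner twist of $M^*$. This gives a bijection of isomorphism classes
\begin{equation}\label{eq-twists}
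\{(G,\xi,z,\beta')\}\longleftrightarrow\{\text{rigid inner twists of }M^*\},
\end{equation}
with automorphism group $M'(F)$ on both sides. The connected centres of $M^*$ and $M'$ are identified over $F$. So a single choice of $\chi$-data $\{\chi_a\}$ serves for all the maps $I_{\beta'}$.

\begin{lem}[{Kaletha \cite[\S6]{KalDC}}]\label{lem-iota}
The $\chi$-data $\{\chi_a\}$ determine a tame L-embedding $\iota:{}^LM\rightarrow{}^LG$ with the following property. Let $T\subseteq M^*$ be a maximal torus. Complete any $\chi$-data for $R(M^*,T)$ by the inflated ones. Then $j^G_T$ is conjugate to $\iota\circ j^M_T$.
\end{lem}

\begin{proof}
We include the argument, since the exact form matters. Choose positive roots of $T$ compatible with a fixed parabolic subgroup over $\bar F$ with Levi factor $M^*$. By \cite[2.6]{LS87}, we have $j^G_T(\sigma)=r(\sigma)n(w_T(\sigma))\rtimes\sigma$. Here $w_T$ is the cocycle in the Weyl group defined by $T$, and $n$ is the Tits section.

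The cochain $r$ of \cite[2.5]{LS87} can be written as follows. The representation $\bigoplus_{\alpha\bmod\Gamma_F}\Ind\chi_\alpha$ of $\cW_F$ is symplectic, and it permutes lines indexed by the roots. Choose vectors $e_\alpha$ in these lines with $(e_\alpha,e_{-\alpha})=1$ for $\alpha>0$, and write $\sigma e_{\sigma^{-1}\alpha}=c_\alpha(\sigma)e_\alpha$. Then, up to a coboundary,
$$r(\sigma)=\prod_{\alpha>0}\alpha(c_\alpha(\sigma)),$$
where roots are regarded as cocharacters of $\hat T$. Indeed, the coset representatives in \emph{loc.\ cit.} give such a basis for a particular gauge. The cochain $s_{p/q}$ of \cite[2.4]{LS87} records the changes of sign needed to pass to another gauge.

For inflated $\chi$-data we can take $c_\alpha=c_a$, where $c_a$ is defined in the same way from $\{\chi_a\}$. The roots outside $M^*$ then contribute $r_M(\sigma)=\prod_{a>0}(\det V_a)(c_a(\sigma))$. This lies in the centre of $\hat M$ and does not depend on $T$. We also have $w_T=w^M_Tw_M$, where $w_M(\sigma)\sigma$ preserves the simple roots of $\hat M$ and does not depend on $T$. The lengths add, so $n(w_T)=n(w^M_T)n(w_M)$. Put
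$$\iota(m\rtimes\sigma)=m\,r_M(\sigma)n(w_M(\sigma))\rtimes\sigma.$$
Then $j_T^G=\iota\circ j^M_T$. The element $\iota(\sigma)$ preserves the pinning of $\hat M$, so this identity also shows that $\iota$ is a homomorphism.
\end{proof}

Now let $(H,\kappa,\eta)$ be an endoscopic triple. Let $\beta_H\in\fh$ be semisimple, with quasi-split elliptic centralizer $M_H$. Suppose that it corresponds to a based generic element $\beta\in\fg^*$. Then $\beta_H$ is generic and $\beta$ is elliptic. Every stable equivalence class of elliptic generic elements of $\fh$ contains such a $\beta_H$. To see this, take a based representative, and adjust it by a bounded central element by applying Lemma \ref{lem-generic}(i) to the roots of $G$.

Choose $\chi$-data for $M^*\subseteq G^*$ and, independently, for $M_H\subseteq H$. We write $\nu$, $\iota$ and $\nu_H$, $\iota_H$ for the resulting objects.

Since $M^*$ is quasi-split, a maximal torus $T$ of $M_H$ has an admissible embedding into $M^*$ over $F$ which carries $\beta_H$ to $\beta$ \cite[\S2]{Kot82}. Conjugate $\eta$ so that $\eta\iota_Hj^{M_H}_T$ and $\iota j^M_T$ agree on $\hat T$. These two maps then differ by a cocycle in $\hat T$. A comparison of roots shows that $\eta(\hat M_H)$ is the connected centralizer of $\kappa$ in $\hat M$. Hence there is a tame L-embedding $\eta_M:{}^LM_H\rightarrow{}^LM$ with
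\begin{equation}\label{eq-square}
\iota\circ\eta_M=\eta\circ\iota_H,
\end{equation}
and $(M_H,\kappa,\eta_M)$ is an endoscopic triple for $M^*$. Its admissible isomorphisms are those of $(H,\kappa,\eta)$ which carry $\beta_H$ to $\beta$.

\begin{prop}\label{prop-factor}
Let $y_H=(s_H,X_H)$ be a regular pair of $M_H$ over $\beta_H$, related to a regular pair $y=(s,X)$ of $M'$ over $\beta'$. Then
$$\Delta^G(y_H,y)\,\nu_H(s_H)=\nu(s)\,\Delta^{M'}(y_H,y).$$
\end{prop}

\begin{proof}
We compute both factors by (\ref{eq-Delta}), with the same regular element $U\in\ft$, chosen close to $\beta'$. We use the inflated $\chi$-data on the roots outside $M'$ and outside $M_H$.

Let $U_0$ be the stable conjugate of $U$ in the Kostant section of $\fm^*$. It is close to $\beta+N_M$. The $G^*(F)$-conjugates of the Kostant section of $\fg^*$ form an open set, by transversality. This set contains $\beta+N_M$, so it contains $U_0$. Hence the same $U_0$ computes the invariant for both groups, and the terms involving $\kappa$ agree.

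By Lemma \ref{lem-iota} and (\ref{eq-square}), the two classes $\mathbf a$ agree. The roots of $M'$ and of $M_H$ contribute equally to the two factors.

For a root $\alpha$ outside $M'$, both $d\alpha(U)$ and $d\alpha(X)$ differ from $d\alpha(\beta')$ by $1$-units. So $\alpha$ contributes $1$ if $\alpha(s)=1$, and otherwise it contributes the corresponding factor of (\ref{eq-nu}). The same holds for the roots of $H$ outside $M_H$. It remains to compare the Weil indices, and both sides give $\gamma(\fm_H)/\gamma(\fg)$.
\end{proof}

\subsection{The main theorem}

We keep the notation above. Let $\Sigma\in\cE(M_H)_{\beta_H}$ be stable. By Proposition \ref{prop-transfer}, the transform of $\Tran^{M'}_{M_H}\Sigma$ is supported on pairs over $\beta'$. So this transfer lies in $\cE(M')_{\beta'}$, by Lemma \ref{lem-type}.

The same applies to the centralizer $M'_H$ of any $\beta'_H\in\fh$ stably conjugate to $\beta_H$. Here we use the trivial triple, whose transfer factor is $\gamma(\fm_H)/\gamma(\fm'_H)=e(M'_H)$. We define
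$$\Ist(\Sigma)=\sum_{\beta'_H}I_{\beta'_H}\big(\Tran^{M'_H}_{M_H}\Sigma\big),$$
where the sum is over the $H(F)$-conjugacy classes in the stable class of $\beta_H$.

\begin{thm}\label{thm-main}
\begin{enumerate}[(i)]
\item The elliptic virtual character $\Ist(\Sigma)$ is stable. Every stable combination of discrete series characters of $H(F)$ is a finite sum of such characters, for various $\beta_H$.
\item For every rigid inner twist $G$ of $G^*$, we have
$$\Tran^G_H\big(\Ist(\Sigma)\big)=\sum_{\beta'}I_{\beta'}\big(\Tran^{M'}_{M_H}\Sigma\big),$$
where $\beta'$ ranges over the $G(F)$-conjugacy classes of elements of $\fg$ stably conjugate to $\beta$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $y'_H$ be a regular pair over $\beta'_H$, and let $y_H=(s_H,X_H)$ be a stable conjugate of it over $\beta_H$. By (\ref{eq-nu}), the rectifying factor at $y'_H$ is $\gamma(\fm'_H)\gamma(\fm_H)^{-1}\nu_H(s_H)$. So (\ref{eq-I}) and Proposition \ref{prop-transfer} give
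\begin{equation}\label{eq-stable}
\Ist(\Sigma)^\sharp(y'_H)=\nu_H(s_H)\Sigma^\sharp(y_H).
\end{equation}
The function $\Ist(\Sigma)^\sharp$ vanishes at the pairs which are not stably conjugate to a pair over $\beta_H$. It is therefore stable, and so is $\Ist(\Sigma)$.

Conversely, let $\Phi$ be a stable combination of discrete series characters of $H(F)$. Choose one $\beta_H$ as above in each stable equivalence class. Let $I_{\beta_H}(\Sigma_{\beta_H})$ be the component of $\Phi$ at $\beta_H$ in the decomposition of Theorem \ref{thm-corr}(iii). On pairs over $\beta_H$ we have $\Sigma^\sharp_{\beta_H}=\nu_H^{-1}\Phi^\sharp$, so $\Sigma_{\beta_H}$ is stable. By (\ref{eq-stable}), $\Phi$ and $\sum\Ist(\Sigma_{\beta_H})$ have the same transform. This proves (i).

For (ii), we compare the transforms of the two sides at an elliptic regular pair $y=(s,X)$ of $G$. By Proposition \ref{prop-transfer}, formula (\ref{eq-stable}) and Lemma \ref{lem-generic}, the left side gives
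\begin{equation}\label{eq-left}
\sum_{y_H}\Delta^G(y_H,y)\,\nu_H(s_H)\,\Sigma^\sharp(y_H).
\end{equation}
The sum is over the stable classes in $M_H$ of pairs over $\beta_H$ which are related to $y$.

If such a $y_H$ exists, then the admissible isomorphism carries $\beta_H$ to some $\beta'\in\fg$ stably conjugate to $\beta$, and $y$ lies over $\beta'$. So both sides vanish unless $y$ lies over such a $\beta'$. Suppose that it does. By Lemma \ref{lem-generic}, $\beta'$ is unique. Hence a pair over $\beta_H$ is related to $y$ for $(H,G)$ if and only if it is related to $y$ for $(M_H,M')$. By Propositions \ref{prop-factor} and \ref{prop-transfer}, the sum (\ref{eq-left}) equals
$$\nu(s)\sum_{y_H}\Delta^{M'}(y_H,y)\Sigma^\sharp(y_H)=\nu(s)\big(\Tran^{M'}_{M_H}\Sigma\big)^\sharp(y).$$
By (\ref{eq-I}), this is the transform of the right side.
\end{proof}

\subsection{Factorization of parameters}

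Let $T$ be a maximal torus and $X\in\ft$. Extend the character $e^Y\mapsto\psi(B(X,Y))$ from $T(F)_{0+}$ to $T(F)$, and let $b_X:P_F\rightarrow\hat T$ be the restriction of its parameter. By \cite[7.10]{Yu09} and (\ref{eq-extend}), the map $X\mapsto b_X$ identifies $\ft/\ft_\bd$ with the group of $\cW_F$-equivariant homomorphisms $P_F\rightarrow\hat T$.

This identification is functorial and compatible with tame base change. Over a splitting field it is therefore equivariant for the Weyl group, and the root $\alpha^\vee$ of $\hat G$ is trivial on the image of $b_X$ if and only if $|d\alpha(X)|\leq1$. Lemma \ref{lem-generic} now gives two facts about generic elements. The centralizer of $b_\beta$ in $\hat G$ is $\hat M$. Also, $b_\beta$ and $b_{\beta'}$ are conjugate if and only if $\beta$ and $\beta'$ are stably equivalent.

For each stable equivalence class of elliptic generic elements of $\fg^*$, we choose a based representative $\beta$, a set of $\chi$-data, and a character $\theta$. Let $\tilde\theta:\cW_F\rightarrow Z(\hat M)^\circ$ be a cocycle representing $\theta$. Its restriction to $P_F$ is $b_\beta$. We write $S_\varphi$ for the centralizer of a parameter $\varphi$ in the dual group.

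\begin{lem}\label{lem-param}
The map $(\beta,\varphi_0)\mapsto\varphi=\iota\circ(\tilde\theta\varphi_0)$, where $\varphi_0$ ranges over the classes of discrete parameters of $M^*$ which are trivial on $P_F$, is a bijection onto the classes of discrete parameters of $G^*$. We have $S^+_\varphi=S^+_{\varphi_0}$.
\end{lem}

\begin{proof}
We have $\varphi|_{P_F}=b_\beta$. The two facts above give the injectivity and the equality of centralizers. In particular, $\varphi$ is discrete.

Let $\varphi$ be any discrete parameter. By (P1), the finite $p$-group $\varphi(P_F)$ lies in a maximal torus $\hat T$, and its centralizer is a Levi subgroup $\hat M$ \cite[Lemma 5.2.2]{Kal19}. Conjugation by $\varphi$ defines an action of $\Gamma_F$ on the based root datum of $\hat M$, hence an $F$-torus $T$. The homomorphism $\varphi|_{P_F}$ is equivariant for this action, so it equals $b_X$ for some $X\in\ft$. As in Lemma \ref{lem-generic}(i), we may take $X$ generic, with centralizer dual to $\hat M$.

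The Weyl orbit of $X$ is defined over $F$, so $X$ is conjugate to a based element $\beta$. The dual group of its centralizer is $\hat M$ with the same Galois action. Indeed, both actions differ from that of $G^*$ by Weyl elements, fix $X$, and preserve the simple roots of $\hat M$. It follows that $\varphi(\sigma)\iota(\sigma)^{-1}\in\hat M$ for all $\sigma\in\cW_F$. Since also $\varphi(\mathrm{SL}_2)\subseteq\hat M$, the parameter $\varphi$ factors through $\iota$. It is discrete, so $\beta$ is elliptic, and we may replace $\beta$ by the chosen representative. Dividing by $\tilde\theta$ gives $\varphi_0$.
\end{proof}

\subsection{Functorial property}

We recall the refined local Langlands conjecture for discrete series \cite[5.4]{Kal16}. The Kottwitz sign does not appear in it because it is part of (\ref{eq-Delta}).

\begin{defn}\label{def-LLC}
Statement $\mathbf L$ is the following. For every quasi-split $G^*$ of rank at most $n$, every $Z$ and every Whittaker normalization, there is a bijection $(\varphi,\mu)\mapsto\pi(\varphi,\mu)$. Its source is the set of classes of discrete parameters $\varphi$ together with an irreducible representation $\mu$ of $\pi_0(S^+_\varphi)$. Its target is the set of discrete series of the rigid inner twists of $G^*$. These bijections have the following properties.
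\begin{enumerate}[(a)]
\item The twist carrying $\pi(\varphi,\mu)$ is the one attached to the character by which $\pi_0((Z(\hat G)^{\Gamma_F})^+)$ acts in $\mu$.
\item The sum $S\Theta_\varphi=\sum\dim\mu\cdot\Theta_{\pi(\varphi,\mu)}$, over the members carried by the trivial twist, is stable.
\item If $(H,\kappa,\eta)$ is an endoscopic triple and $\varphi=\eta\circ\varphi_H$, then on every rigid inner twist $G$,
$$\Tran^G_H(S\Theta_{\varphi_H})=\sum\tr\mu(\kappa)\,\Theta_{\pi(\varphi,\mu)},$$
where the sum is over the members carried by $G$.
\end{enumerate}
Statement $\mathbf L_0$ is the same statement for parameters trivial on $P_F$ and representations of depth zero.
\end{defn}

\begin{thm}\label{thm-LLC}
Statement $\mathbf L_0$ implies Statement $\mathbf L$. The bijection is given by
\begin{equation}\label{eq-LLC}
\pi\big(\iota\circ(\tilde\theta\varphi_0),\mu\big)=I_{\beta'}\big(\theta\otimes\pi(\varphi_0,\mu)\big),
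\end{equation}
where $(G,\xi,z,\beta')$ corresponds under (\ref{eq-twists}) to the twist of $M^*$ carrying $\pi(\varphi_0,\mu)$.
\end{thm}

\begin{proof}
Formula (\ref{eq-LLC}) defines a bijection, by Lemma \ref{lem-param}, the bijection (\ref{eq-twists}) and Theorem \ref{thm-corr}(iii). Property (a) follows from the functoriality of the duality in \cite{Kal16} for the inclusion $M^*\subseteq G^*$.

Apply property (c) of $\mathbf L_0$ to the trivial triple of $M^*$. It shows that, on the elliptic set,
\begin{equation}\label{eq-packet}
S\Theta_\varphi=\Ist(\theta\cdot S\Theta_{\varphi_0}).
\end{equation}
So (b) follows from Theorem \ref{thm-main}(i).

For (c), write $\varphi_H=\iota_H\circ(\tilde\theta_H\varphi_{H,0})$, using the choices made for $H$. After adding a bounded central element to $\beta_H$, we may assume that it corresponds to one of the representatives $\beta$ chosen for $G^*$. We may also use on $\fh$ the form induced by $B$. By Remark \ref{rmk-indep}, neither step changes $\Ist$. With $\eta_M$ as in (\ref{eq-square}), put
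$$\eta_0(m\rtimes\sigma)=\tilde\theta(\sigma)^{-1}\eta_M\big(\tilde\theta_H(\sigma)m\rtimes\sigma\big).$$
This L-embedding is tame, because $\eta_M\circ b_{\beta_H}=b_\beta$. By (\ref{eq-square}), we have $\varphi=\iota\circ(\tilde\theta\varphi_0)$ with $\varphi_0=\eta_0\circ\varphi_{H,0}$.

On group elements, the transfer factor for $\eta_0$ is that for $\eta_M$ multiplied by $\theta_H\theta^{-1}$. So property (c) of $\mathbf L_0$, for the triple $(M_H,\kappa,\eta_0)$, reads
$$\Tran^{M'}_{M_H}(\theta_H\cdot S\Theta_{\varphi_{H,0}})=\sum\tr\mu(\kappa)\,\Theta_{\theta\otimes\pi(\varphi_0,\mu)}.$$
Apply $I_{\beta'}$ and sum over $\beta'$. The right side becomes the right side of (c), by (\ref{eq-LLC}). The left side becomes $\Tran^G_H(S\Theta_{\varphi_H})$, by Theorem \ref{thm-main}(ii) and formula (\ref{eq-packet}) for $H$.
\end{proof}

The proof treats one parameter at a time. For a given $\varphi$, it uses $\mathbf L_0$ only for $\varphi_0$ and for the parameters $\varphi_{H,0}$ through which $\varphi_0$ factors. We end with a case in which this input can be checked directly.

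\begin{cor}\label{cor-St}
Let $\varphi$ be a discrete parameter such that $\varphi|_{\mathrm{SL}_2}$ is principal in the centralizer of $\varphi(P_F)$. Then (\ref{eq-LLC}), applied to twists of Steinberg representations, defines a packet of distinct discrete series $\pi(\varphi,\mu)$, indexed by the irreducible representations of $\pi_0(S^+_\varphi)$. These packets satisfy (a), (b) and (c).
\end{cor}

\begin{proof}
We may take $\varphi_0|_{\mathrm{SL}_2}$ to be the principal homomorphism defined by the pinning of $\hat M$. Its centralizer in ${}^LM$ is $Z(\hat M)\rtimes\cW_F$. So $\varphi_0|_{\cW_F}$ is given by a tame cocycle in $Z(\hat M)$. This cocycle defines a depth-zero character $\theta_0$ of every inner form $M'(F)$.

Moreover, $S_{\varphi_0}=Z(\hat M)^{\Gamma_F}$. So the characters $\mu$ of $\pi_0(S^+_{\varphi_0})$ correspond bijectively to the rigid inner twists $M'$ of $M^*$ \cite{Kal16}. We put $\pi(\varphi_0,\mu)=\theta_0\otimes\mathrm{St}_{M'}$. On the elliptic set, its character is $(-1)^{l(M')}\theta_0$, where $l(M')$ is the semisimple $F$-rank. In particular it is stable.

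Suppose that $\varphi=\eta\circ\varphi_H$. Since $\kappa$ is central in $\hat M$, we can identify $M_H$ with $M^*$ so that $\eta_0$ is a central twist. Then $\varphi_H$ is a parameter of the same kind as $\varphi$; let $\theta_{H,0}$ be the corresponding character. By (\ref{eq-Delta}), the transfer factor for $\eta_0$ is $e(M')\mu(\kappa)\theta_0\theta_{H,0}^{-1}$. Since $e(M')=(-1)^{l(M^*)-l(M')}$, the identity (c) holds for $\varphi_0$. The proof of Theorem \ref{thm-LLC} now applies.
\end{proof}

\end{document}
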